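# Natural quantization exists on every parabolic geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lecomte and Ovsienko showed that a flat projective structure determines a total symbol calculus. Their theorem has since been extended to curved geometries modelled on flag manifolds with abelian nilradical. We prove that a natural total symbol calculus exists on every Cartan geometry modelled on any flag manifold $G/P$. It exists for operators from $\lambda$-densities to $\mu$-densities whenever $\mu-\lambda$ is not a positive rational number, and in particular for $\lambda=\mu$. We count the equivariant quantizations of $G/P$, determine when there is only one, and show that each extends to all curved geometries. As a consequence we solve R. Brylinski's existence and extension problems for equivariant star products on $T^*(G/P)$.

## 1. Introduction

### Setting

Let $G$ be a real semisimple Lie group. Let $P=G_0\ltimes P_+$ be a parabolic subgroup, associated with a grading of the Lie algebra as in [ČSl]. Gothic letters denote complexified Lie algebras:
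$$\mathfrak g=\bigoplus_i\mathfrak g_i=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n,\qquad \mathfrak l=\mathfrak g_0,\qquad \mathfrak p=\mathfrak l\oplus\mathfrak n .$$
Choose a Cartan subalgebra in $\mathfrak l$ and a positive system containing the roots of $\mathfrak n$. Let $\rho$ be the half-sum of the positive roots and $\rho_{\mathfrak n}$ the half-sum of the roots of $\mathfrak n$. A weight is *real* if its values on the simple coroots are real, and *dominant* if they are real and nonnegative.

A *parabolic geometry* is a Cartan geometry $(\mathcal G\to M,\omega)$ of type $(G,P)$. We never assume normality, and we assume regularity only where stated. Examples include projective, conformal, CR and quaternionic contact structures, path geometries and $(2,3,5)$-distributions.

A *$P$-module* is a complex representation that is a union of finite-dimensional ones and is semisimple under $G_0$. This class contains $\mathfrak g$ and is closed under subquotients and tensor products. A finite-dimensional $P$-module and its associated bundle are denoted by the same letter. The bundle $|\Lambda|^t$ of $t$-densities comes from a character with differential $2t\rho_{\mathfrak n}$.

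For finite-dimensional $P$-modules $E,F$, the bundle of symbols of order $k$ is
$$\Sigma^k=S^k(\mathfrak g/\mathfrak p)\otimes\operatorname{Hom}(E,F).$$
A *natural quantization of order $k$* assigns to every geometry a linear map $Q_k:\Gamma(\Sigma^k)\to\operatorname{Diff}^k(E,F)$ such that:

- $Q_k(\sigma)$ has principal symbol $\sigma$;
- $(\sigma,s)\mapsto Q_k(\sigma)s$ is a bidifferential operator on $M$;
- $Q_k$ commutes with local isomorphisms of geometries.

A *natural quantization* is a choice of $Q_k$ for every $k$. Then $Q=\bigoplus Q_k$ is a bijection from symbols to differential operators, and its inverse is a total symbol map. On the single geometry $G/P$ we speak of an *equivariant quantization*.

### What was known

Existence and uniqueness were proved for flat projective structures by Lecomte and Ovsienko [LO], and for flat conformal structures by Duval, Lecomte and Ovsienko [DLO]. Boniver and Mathonet [BM] treated flat structures with abelian $\mathfrak n$.

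Lecomte's conjecture that the projective quantization has a curved analogue was proved by Bordemann [Bo]. Hansoul [H] and Mathonet and Radoux [MR] treated more general bundles and conformal structures. The most general curved result is due to Čap and Šilhan [ČŠ]. It covers all irreducible bundles when $\mathfrak n$ is abelian, outside a finite set of density weights in each order.

For nonabelian $\mathfrak n$, Conley and Ovsienko [CO] treat the flat contact projective case, and Kroeske [K] constructs families of invariant bilinear pairings. I know of no general existence theorem for these geometries, even for CR structures.

Brylinski [Br] posed the problem for half-densities on arbitrary flag manifolds. She constructed equivariant quantizations of the subalgebra of global algebraic symbols and asked whether they extend to smooth symbols.

### Results

**Theorem A.** *For every $(G,P)$, a natural quantization exists in each of the following cases.*

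1. *$E=|\Lambda|^\lambda$ and $F=|\Lambda|^\mu$, where $\lambda,\mu\in\mathbb C$ and $\mu-\lambda\notin\mathbb Q_{>0}$.*
2. *$E=F$ is any line bundle. More generally, $E=V\otimes\mathbb C_\chi$ and $F=W\otimes\mathbb C_\psi$, where $V,W$ are restrictions of $G$-modules and $\chi,\psi$ are characters of $P$ with $d\chi-d\psi$ dominant.*

*It is given by universal formulas, polynomial in the curvature and its invariant derivatives.*

Some exceptional values are unavoidable in (1), for every $(G,P)$; see §7.

**Theorem B.** *Let $E,F$ be arbitrary finite-dimensional $P$-modules, and consider operators from $E$ to $F\otimes|\Lambda|^t$.*

1. *For each $k$, a natural quantization of order $k$ exists on regular geometries for all but finitely many $t\in\mathbb C$.*
2. *If the weights of $\operatorname{Hom}(E,F)$ are real, there is a $t_0$ such that for every real $t\le t_0$ a natural quantization exists in all orders, on all geometries.*

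**Theorem C.** *Let $E=F$ be a line bundle.*

1. *The equivariant quantizations of order $k$ on $G/P$ form an affine space of dimension*
$$\sum_{j<k}\dim\operatorname{Hom}_{G_0}(S^k\mathfrak n,S^j\mathfrak n).$$
2. *Each of them extends to a natural quantization on all geometries of type $(G,P)$.*
3. *Suppose $\mathfrak g$ is simple and $G_0$ is connected. The equivariant quantization is unique in all orders if and only if $\mathfrak n$ is abelian or $\mathfrak p$ is the maximal parabolic of type $(C_n,\alpha_1)$ or $(B_n,\alpha_n)$.*

**Theorem D.** *Every parabolic geometry carries a natural star product on $\operatorname{Pol}(T^*M)$ satisfying Brylinski's axioms, recalled in §6. Every equivariant quantization of the algebraic symbols on $G/P$ in her sense, including her preferred one, extends to a natural quantization inducing such a star product.*

### Method and inputs

The usual method separates symbols of different orders by Casimir operators. For nonabelian $\mathfrak n$ it can fail at $\lambda=\mu$. In three-dimensional CR geometry, $S^2\mathfrak n$ contains the weight $2\alpha_1$ and $S^3\mathfrak n$ contains
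$$2\alpha_1+\alpha_2=s_2(2\alpha_1+\rho)-\rho .$$
No central element of $U(\mathfrak g)$ separates these.

We show instead that the obstruction groups vanish. The first step (§2) shows that a vanishing theorem for highest weight modules persists in the presence of arbitrary curvature. The second (§3) proves that vanishing theorem, using a result of Davis and Mason-Brown [DMB] on Hodge modules.

For zero shift, the statement about highest weight modules is dual to Joseph's theorem [J] that the associated graded of the ring of differential operators on the big cell is injective in parabolic category $\mathcal O$. The Borel case is due to Joseph, Letzter and Zelikson [JLZ]. Thus flat existence for $\lambda=\mu$ can also be deduced from [J], a consequence that seems not to have been noticed. Whenever $E=F$ is a line bundle, [J] can replace the Hodge theory below.

## 2. Vanishing persists under curvature

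Let $\mathcal C$ be the category of locally finite $\mathfrak p$-modules that are semisimple over $\mathfrak l$. For $V\in\mathcal C$ put
$$H^i(V)=H^i(\mathfrak p,\mathfrak l;V),$$
the cohomology of the complex $\operatorname{Hom}_{\mathfrak l}(\Lambda^\bullet\mathfrak n,V)$. These functors have long exact sequences and commute with directed unions.

For a $P$-module $V$ we have $V^P=(V^{\mathfrak p})^{G_0}$, and taking $G_0$-invariants is exact. Hence:

$(*)$ *If $V\to V''$ is a surjection of $P$-modules whose kernel has $H^1=0$, then $V^P\to (V'')^P$ is surjective.*

A *weak module* is an object $N\in\mathcal C$ with a linear map $\mathfrak g\to\operatorname{End}N$ that extends the action of $\mathfrak p$ and satisfies
$$axv-xav=[a,x]v\qquad(a\in\mathfrak p,\ x\in\mathfrak g,\ v\in N).$$
No relation is imposed between two elements of $\mathfrak n^-$. The semiholonomic Verma modules of Eastwood and Slovák [ES] are examples.

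Call a finite-dimensional $A\in\mathcal C$ *acyclic* if $H^i(A\otimes N)=0$ for all $i>0$ and all weak modules $N$. Acyclicity is preserved by extensions. It is also preserved by tensoring with a finite-dimensional $\mathfrak g$-module $V$, because $V\otimes N$ is again a weak module.

Grade each object of $\mathcal C$ by the real parts of the eigenvalues of the grading element. Call $N$ *bounded* if $N_{\ge c}$ is finite-dimensional for every real $c$. Write $L(\eta)$ for the simple $\mathfrak g$-module of highest weight $\eta$, where $\eta$ is dominant integral for $\mathfrak l$.

**Lemma 2.1.** *Let $A\in\mathcal C$ be finite-dimensional with top degree $-c$, let $N$ be a bounded weak module, and fix $i$. Suppose $H^i(A\otimes L(\eta))=0$ whenever $\eta$ is the highest weight of an $\mathfrak l$-constituent of $N_{\ge c}$. Then $H^i(A\otimes N)=0$.*

*Consequently, $A$ is acyclic if $H^i(A\otimes L(\eta))=0$ for all $\eta$ and all $i>0$.*

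*Proof.* In a weak module, $\mathfrak g_r$ shifts degrees by $r$. The weak submodule generated by a $\mathfrak p$-submodule $W$ is $T(\mathfrak n^-)W$, where $T$ denotes the tensor algebra. To see this, commute elements of $\mathfrak p$ to the right.

We use induction on $\dim N_{\ge c}$. If it is zero, then $A\otimes N$ lies in negative degrees and the cochain complex vanishes.

Otherwise choose an irreducible $\mathfrak l$-submodule $W$ of top degree in $N$, with highest weight $\eta$. Then $\mathfrak nW=0$. Put $N_1=T(\mathfrak n^-)W$. Let $N_2$ be the sum of all weak submodules of $N_1$ lying in degrees below that of $W$. Then $L=N_1/N_2$ is a simple weak module with top part $W$.

Consider the operators $R(x,y)=xy-yx-[x,y]$ on $L$. They vanish if $x$ or $y$ lies in $\mathfrak p$. For $a\in\mathfrak p$ they satisfy
$$[a,R(x,y)]=R([a,x],y)+R(x,[a,y]).$$
Their images therefore span a $\mathfrak p$-submodule lying below the top degree. It generates a proper weak submodule, so it is zero. Thus $L$ is a $\mathfrak g$-module, and $L=L(\eta)$.

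The induction hypothesis applies to $N_2$ and $N/N_1$, and the long exact sequences give the first claim. The second follows because every weak module is a directed union of finitely generated ones, and these are bounded. ∎

**Lemma 2.2.** *Let $A\in\mathcal C$ be irreducible, and let $\zeta$ be the highest weight of $A^*$. If $i>0$ and $H^i(A\otimes L(\eta))\ne0$, then $\eta-\zeta$ lies in the root lattice, and*
$$(\eta+\rho,\eta+\rho)=(\zeta+\rho,\zeta+\rho),\qquad(\eta-\zeta,\rho_{\mathfrak n})>0 .$$

*Proof.* The group equals $\operatorname{Hom}_{\mathfrak l}(A^*,H^i(\mathfrak n,L(\eta)))$. By the Casselman–Osborne theorem [CaO], $\zeta+\rho$ and $\eta+\rho$ are conjugate under the Weyl group.

Also, $\zeta$ is a weight of $\Lambda^i\mathfrak n^*\otimes L(\eta)$. So $\eta-\zeta$ is a sum of positive roots, at least $i$ of which are roots of $\mathfrak n$. Finally, $\rho_{\mathfrak n}$ is orthogonal to the roots of $\mathfrak l$ and pairs positively with those of $\mathfrak n$. ∎

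## 3. Symbols are acyclic

Let $\mathbf G$ be the simply connected complex group with Lie algebra $\mathfrak g$, and let $X=\mathbf G/\mathbf P$ be the complex flag variety of type $\mathfrak p$. Write $T_X$ for its tangent sheaf and $K$ for the class of $\omega_X$.

For $\nu\in\operatorname{Pic}(X)\otimes\mathbb R$, let $\mathcal D_\nu$ be the corresponding sheaf of twisted differential operators. We normalize it so that it acts on the line bundle $\nu$ when $\nu$ is integral. A real character $\delta$ of $\mathfrak p$ has a class $[\delta]$, obtained by linear extension of $\delta\mapsto\mathbf G\times_{\mathbf P}\mathbb C_\delta$. This class is nef exactly when $-\delta$ is dominant.

We use three known results. See [DV, §2] for twisted Hodge modules.

- **Hodge vanishing** [DMB, Theorem 1.11], extending [DV, Theorem 1.3]. Let $Y$ be a partial flag variety and $a$ a real class with $a-K_Y/2$ nef. If $\mathcal M$ is a mixed Hodge $\mathcal D_a$-module, then $H^i(Y,F_p\mathcal M)=0$ for all $i>0$ and all $p$.
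- **Global generation** [BB]. If $\nu$ is nef, every quasi-coherent $\mathcal D_\nu$-module is generated by its global sections. The statement on $X$ follows by pullback from that on the full flag variety.
- **Casselman's theorem** [W, §3.8], applied to $\mathbf G$ as a real group. If $H$ is a nonzero finitely generated admissible Harish-Chandra bimodule and $\mathfrak u$ is the nilradical of a Borel subalgebra, then $H/H\mathfrak u\ne0$.

**Theorem 3.1.** *If $\nu$ is nef and $\mathcal M$ is any quasi-coherent $\mathcal D_\nu$-module, then*
$$H^i(X,S^jT_X\otimes_{\mathcal O}\mathcal M)=0\qquad(i>0,\ j\ge0).$$

*Proof. Step 1: Hodge modules.* Suppose $\mathcal M$ underlies a twisted mixed Hodge module. We push it forward along the diagonal $\Delta:X\to Y=X\times X$. For line bundles on the full flag variety, this use of the diagonal appears in the introduction of [DV].

Put $a=(K/2,\,K/2+\nu)$. Then $a-K_Y/2=(0,\nu)$ is nef, and $\Delta^*a=K+\nu$. So
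$$\mathcal M'=\Delta_+(\mathcal M\otimes\omega_X)$$
is a mixed Hodge $\mathcal D_a$-module.

The direct image of a left module under a closed embedding involves the determinant of the normal bundle. Here this is $\omega_X^{-1}$, which cancels the factor $\omega_X$. Thus, up to a shift of grading,
$$\operatorname{gr}^F\mathcal M'\cong\Delta_*\big(S(T_X\oplus T_X)\otimes_{S(T_X)}\operatorname{gr}^F\mathcal M\big)\cong\Delta_*\big(S(T_X)\otimes_{\mathcal O}\operatorname{gr}^F\mathcal M\big).$$
In the middle term $T_X$ is embedded diagonally. The second isomorphism uses the complement $T_X\oplus0$.

By Hodge vanishing, $\operatorname{gr}^F\mathcal M'$ has no higher cohomology. The same then holds for each summand $S^jT_X\otimes\operatorname{gr}^F_p\mathcal M$. Since $F$ is exhaustive and bounded below, it holds for $S^jT_X\otimes\mathcal M$.

*Step 2: a test module.* The module $\mathcal T=\mathcal D_\nu/\mathcal D_\nu\mathfrak u$ is coherent and equivariant under the unipotent group $\exp\mathfrak u$, whose orbits are the Bruhat cells. So it has finite length, and its simple factors are intermediate extensions of the structure sheaves of cells. Since $\nu$ is real, these underlie twisted Hodge modules. By Step 1, the theorem holds for $\mathcal T$.

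*Step 3: all modules.* Fix $j$, and suppose the theorem fails. Take the largest $i>0$ for which the functor
$$\Phi(\mathcal M)=H^i(X,S^jT_X\otimes\mathcal M)$$
is nonzero. Then $\Phi$ is right exact and commutes with direct sums. By global generation, $H=\Phi(\mathcal D_\nu)$ is nonzero.

Right multiplication on $\mathcal D_\nu$ makes $H$ a right $U(\mathfrak g)$-module with a central character. The group $\mathbf G$ acts rationally and compatibly on $H$. The formula $xh=\operatorname{ad}(x)h+hx$ therefore makes $H$ a bimodule with locally finite adjoint action.

Filter $H$ using the order filtration of $\mathcal D_\nu$. Then $\operatorname{gr}H$ is an $S(\mathfrak g)$-subquotient of $H^i(T^*X,\pi^*S^jT_X)$, where $\pi:T^*X\to X$ is the projection. This module is finitely generated because the moment map is proper. So $H$ is finitely generated on the right.

By Kostant's theorem, a quotient of $U(\mathfrak g)$ by a central character has finite $\mathbf G$-multiplicities. Hence $H$ is admissible, and Casselman's theorem gives $H/H\mathfrak u\ne0$. But right exactness gives $H/H\mathfrak u=\Phi(\mathcal T)$, which is zero by Step 2. This is a contradiction. ∎

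**Theorem 3.2.** *Let $\delta$ be a character of $\mathfrak p$. The module $S^j(\mathfrak g/\mathfrak p)\otimes\mathbb C_\delta$ is acyclic for every $j$ in each of these cases:*

1. *$-\delta$ is dominant;*
2. *$\delta=2t\rho_{\mathfrak n}$ with $t\in\mathbb C\setminus\mathbb Q$.*

*Proof.* Put $A=S^j(\mathfrak g/\mathfrak p)\otimes\mathbb C_\delta$. By Lemma 2.1 it suffices to test against $L=L(\eta)$.

(1) If $\eta+\delta$ is not integral, the cochain complex is zero. Otherwise $\mathbb C_\delta\otimes L$ integrates to a rational $\mathbf P$-module. Let $\mathcal L$ be the associated quasi-coherent sheaf on $X$. Its sections are equivariant functions $f$ on open subsets of $\mathbf G$. For $x\in\mathfrak g$ define
$$(\nabla_xf)(g)=\frac d{d\tau}\Big|_{0}f(e^{-\tau x}g)-(\operatorname{Ad}_{g^{-1}}x)\,f(g),$$
where the last term uses the action of $\mathfrak g$ on $L$.

The first term is the natural action of $\mathfrak g$, and the term subtracted is an equivariant $\mathcal O$-linear action. So $\nabla$ is a Lie algebra action satisfying the Leibniz rule. Whenever $y=\operatorname{Ad}_{g^{-1}}x$ lies in $\mathfrak p$, we have $(\nabla_xf)(g)=\delta(y)f(g)$. These are the defining relations of $\mathcal D_{[\delta]}$, so $\mathcal L$ is a $\mathcal D_{[\delta]}$-module.

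Bott's description of the cohomology of homogeneous bundles [Bt] and Theorem 3.1 now give
$$H^i(A\otimes L)=H^i(X,S^jT_X\otimes\mathcal L)^{\mathbf G}=0\qquad(i>0).$$

(2) Suppose some composition factor of $A$ has nonzero higher cohomology against $L(\eta)$. In Lemma 2.2 write $\zeta=\zeta_0-2t\rho_{\mathfrak n}$ and $\eta=\eta_0-2t\rho_{\mathfrak n}$. The lemma gives
$$t=\frac{(\eta_0-\zeta_0,\ \eta_0+\zeta_0+2\rho)}{4(\eta_0-\zeta_0,\ \rho_{\mathfrak n})},\tag{3.1}$$
with nonzero denominator. Here $\zeta_0$ and $\eta_0$ lie in the root lattice, so $t\in\mathbb Q$. ∎

**Corollary 3.3.** *Let $B\in\mathcal C$ be finite-dimensional with real weights. There is a $t_0$ such that $S^j(\mathfrak g/\mathfrak p)\otimes B\otimes\mathbb C_{2t\rho_{\mathfrak n}}$ is acyclic for all $j$ and all real $t\le t_0$.*

*Proof.* We may assume $B$ is irreducible. Then $B=B'\otimes\mathbb C_\delta$, where $B'$ is a rational $\mathbf P$-module and $\delta$ is real.

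Since $-K$ is ample, the bundle $\mathcal B$ associated with $B'$ has a left resolution whose $r$-th term is a sum of copies of some $\omega_X^{m_r}$. The resolution is locally split, so it stays exact after tensoring.

For all sufficiently negative $t$, the classes $[\delta]+(t+m_r)K$ with $r\le\dim X$ are nef. Theorem 3.1 and dimension shifting then give
$$H^i(X,S^jT_X\otimes\mathcal B\otimes\mathcal M)=0\qquad(i>0)$$
for every $j$ and every $\mathcal D_{[\delta]+tK}$-module $\mathcal M$. Conclude as in Theorem 3.2(1). ∎

## 4. Construction of the quantization

Regard sections of associated bundles as equivariant functions on $\mathcal G$. For $x\in\mathfrak g$, let $\tilde x=\omega^{-1}(x)$. Let $P$ act on functions by $(p\cdot f)(u)=f(up)$. The derivative of this action is $a\mapsto\tilde a$. If $\kappa:\mathcal G\to\Lambda^2(\mathfrak g/\mathfrak p)^*\otimes\mathfrak g$ is the curvature function, then
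$$p\cdot(\tilde xf)=\widetilde{\operatorname{Ad}_px}\,(p\cdot f),\qquad[\tilde x,\tilde y]=\omega^{-1}\big([x,y]-\kappa(x,y)\big).\tag{4.1}$$

Fix $E$, $F$, $k$ and a class of geometries. A *datum* is a geometry in this class together with a section $\sigma$ of $\Sigma^k$.

**Coefficients.** Consider the expressions
$$\big(\tilde x_1\cdots\tilde x_r\langle\alpha,\sigma\rangle\big)\prod_{b=1}^m\big(\tilde y_{b,1}\cdots\tilde y_{b,r_b}\langle\beta_b,\kappa\rangle\big),\tag{4.2}$$
where $r,m,r_b\ge0$ and $\alpha,\beta_b$ are linear functionals. Each assigns a function on $\mathcal G$ to every datum. Let $\mathcal N$ be their linear span, with two elements identified when they agree on all data.

By (4.1), $P$ acts on $\mathcal N$. The expressions of a given shape span a quotient of a finite tensor product of finite-dimensional $P$-modules. So $\mathcal N$ is a $P$-module. The vector fields $\tilde x$ act on it by the Leibniz rule, and they make $\mathcal N$ a weak module.

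**Operators.** Let $\mathcal P^j$ be the span of the rules
$$s\longmapsto n\cdot\varphi(\tilde x_1\cdots\tilde x_is),\qquad n\in\mathcal N,\quad\varphi\in\operatorname{Hom}(E,F),\quad i\le j,\tag{4.3}$$
and put $\mathcal P^{-1}=0$. For each datum, such a rule sends sections of $E$ to functions $\mathcal G\to F$. Again we identify rules that agree on all data.

Let $P$ act on rules by
$$(p\cdot\Psi)(s)(u)=p\big(\Psi(s)(up)\big).$$
By (4.1), $\mathcal P^j$ is a quotient of the $P$-module $\mathcal N\otimes T^{\le j}(\mathfrak g)\otimes\operatorname{Hom}(E,F)$. A rule is $P$-invariant exactly when it sends sections of $E$ to sections of $F$. It is then a natural bidifferential operator in $(\sigma,s)$, of order at most $j$ in $s$.

**Lemma 4.1.** *The principal symbol gives an exact sequence of $P$-modules*
$$0\to\mathcal P^{j-1}\to\mathcal P^j\to\Sigma^j\otimes\mathcal N\to0.\tag{4.4}$$

*Proof.* For $u\in\mathcal G$, the value $\Psi(s)(u)$ depends only on the $j$-jet of $s$ at the image of $u$ in $M$. The frame $u$ identifies its symbol of order $j$ with an element of $\Sigma^j$.

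For (4.3) with $i=j$, this element is $n(u)\,\bar x_1\cdots\bar x_j\otimes\varphi$, where $\bar x$ is the class of $x$ in $\mathfrak g/\mathfrak p$. We therefore get a surjective $P$-map $\mathcal P^j/\mathcal P^{j-1}\to\Sigma^j\otimes\mathcal N$.

Now interchange two adjacent vector fields in (4.3). By (4.1) and the Leibniz rule, the difference is a sum of terms with fewer derivatives of $s$. Their coefficients are multiples of $n$ by constants or by derivatives of components of $\kappa$, so they lie in $\mathcal N$. Thus, modulo $\mathcal P^{j-1}$, the rule is symmetric in $x_1,\dots,x_j$.

It also vanishes modulo $\mathcal P^{j-1}$ when $x_j\in\mathfrak p$, since then $\tilde x_js=-x_js$. So (4.3) defines a map $\Sigma^j\otimes\mathcal N\to\mathcal P^j/\mathcal P^{j-1}$, which is inverse to the symbol map. ∎

**Proposition 4.2.** *If $H^1(\Sigma^j\otimes\mathcal N)=0$ for all $j<k$, then a natural quantization of order $k$ exists on the given class of geometries.*

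*Proof.* By (4.4), $H^1(\mathcal P^{k-1})=0$. Take dual bases $v_a,v^a$ of $\Sigma^k$ and its dual. The element
$$\sum_a v_a\otimes\langle v^a,\sigma\rangle\in\Sigma^k\otimes\mathcal N$$
is $P$-invariant and represents $\sigma$ itself. By $(*)$ it lifts to an element of $(\mathcal P^k)^P$. This lift is the required $Q_k$. ∎

**Proof of Theorem A.** In case (1), $\Sigma^j=S^j(\mathfrak g/\mathfrak p)\otimes\mathbb C_{2t\rho_{\mathfrak n}}$ with $t=\mu-\lambda$. Either $t\notin\mathbb Q$ or $t\le0$, so $\Sigma^j$ is acyclic by Theorem 3.2.

In case (2), $\Sigma^j$ is the tensor product of the $\mathfrak g$-module $\operatorname{Hom}(V,W)$ with a module covered by Theorem 3.2(1). So it is acyclic too.

Since $\mathcal N$ is a weak module, Proposition 4.2 applies for every $k$. The resulting formulas are polynomial by (4.2). ∎

**Proof of Theorem B.** Part (2) follows in the same way from Corollary 3.3.

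For (1), take the class of regular geometries. Regularity means that $\kappa$ takes values in the part $\mathcal K$ of $\Lambda^2(\mathfrak g/\mathfrak p)^*\otimes\mathfrak g$ of positive degree. As in Lemma 2.1, derivatives along $\mathfrak n^-$ suffice in (4.2). Hence $\mathcal N$ is an $\mathfrak l$-module quotient of $N^\circ\otimes\mathbb C_{-2t\rho_{\mathfrak n}}$, where
$$N^\circ=T(\mathfrak n^-)\otimes\big(S^k(\mathfrak g/\mathfrak p)\otimes\operatorname{Hom}(E,F)\big)^*\otimes S\big(T(\mathfrak n^-)\otimes\mathcal K^*\big).$$
This module is independent of $t$. It is bounded because $\mathfrak n^-$ and $\mathcal K^*$ lie in negative degrees.

Apply Lemma 2.1 to $\mathcal N$ and to each composition factor of $\Sigma^j$ with $j<k$. Changing $t$ shifts the threshold $c$ and the degrees of $\mathcal N$ by the same amount. So only finitely many pairs $(\zeta_0,\eta_0)$ are involved, independently of $t$.

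By Lemma 2.2, each pair can obstruct vanishing only at the single value (3.1). For all other $t$, Proposition 4.2 applies. ∎

## 5. Proof of Theorem C

Here $\Sigma^j=S^j(\mathfrak g/\mathfrak p)$ is acyclic for all $j$. Let $\mathcal N$ and $\mathcal P^j$ refer to the class of all geometries, and let $\mathcal N_0$ and $\mathcal P_0^j$ refer to $G/P$ alone.

Evaluation at the identity of $G$ identifies $\mathcal N_0$ with the space of linear functionals on finite jets of $\sigma$ at the origin:
$$\mathcal N_0=U(\mathfrak g)\otimes_{U(\mathfrak p)}(\Sigma^k)^*.$$
An equivariant bidifferential operator is determined by its value at the identity. So every equivariant $Q_k$ lies in $(\mathcal P_0^k)^P$, and these quantizations form an affine space over $(\mathcal P_0^{k-1})^P$.

**(1)** By (4.4) and $(*)$,
$$\dim(\mathcal P_0^{k-1})^P=\sum_{j<k}\dim(\Sigma^j\otimes\mathcal N_0)^P.$$
The complex $\operatorname{Hom}_{G_0}(\Lambda^\bullet\mathfrak n,\Sigma^j\otimes\mathcal N_0)$ is finite-dimensional, and it is exact in positive degrees by acyclicity. Its Euler characteristic is therefore $\dim(\Sigma^j\otimes\mathcal N_0)^P$.

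As a $G_0$-module, $\mathcal N_0\cong S(\mathfrak n^*)\otimes(\Sigma^k)^*$. The Koszul identity
$$\sum_i(-1)^i\,[\Lambda^i\mathfrak n^*\otimes S^{m-i}\mathfrak n^*]=0\qquad(m>0)$$
reduces the Euler characteristic to $\dim\operatorname{Hom}_{G_0}(\Sigma^k,\Sigma^j)$. Since $(\Sigma^j)^*=S^j\mathfrak n$, this proves the formula.

**(2)** Restriction $\mathcal N\to\mathcal N_0$ is a surjection of weak modules. Let $\mathcal N'$ be its kernel. By (4.4), the kernel of $\mathcal P^{k-1}\to\mathcal P_0^{k-1}$ has a filtration with quotients $\Sigma^j\otimes\mathcal N'$. Its $H^1$ vanishes, so $(\mathcal P^{k-1})^P\to(\mathcal P_0^{k-1})^P$ is surjective. We can therefore correct any natural $Q_k$ so that it has a prescribed restriction to $G/P$.

**(3)** By (1), uniqueness holds exactly when no irreducible $\mathfrak l$-module occurs in two different degrees of $S(\mathfrak n)$. This condition holds in the three listed cases:

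- If $\mathfrak n$ is abelian, the grading element detects the degree.
- For $(C_n,\alpha_1)$, we have $\mathfrak n=V\oplus\mathbb C$ with $V$ the standard $\mathfrak{sp}_{2n-2}$-module. In $S^aV\otimes S^b\mathbb C$, the symplectic type determines $a$ and the grading element determines $a+2b$.
- For $(B_n,\alpha_n)$, we have $\mathfrak n=V\oplus\Lambda^2V$ with $\mathfrak l=\mathfrak{gl}(V)$. The Young diagrams in $S^b(\Lambda^2V)$ have even columns. By Pieri's rule, a diagram in $S^aV\otimes S^b(\Lambda^2V)$ has $a$ odd columns and $a+2b$ boxes.

For the converse, suppose first that two distinct irreducible summands of $\mathfrak n$ have nonzero bracket. Their tensor product is a summand of $S^2\mathfrak n$, so $\operatorname{Hom}_{\mathfrak l}(S^2\mathfrak n,\mathfrak n)\ne0$.

This happens when $\mathfrak g_3=[\mathfrak g_1,\mathfrak g_2]\ne0$. It also happens when $\mathfrak p$ is not maximal. In that case, take two simple roots outside $\mathfrak l$ joined by a Dynkin path whose interior nodes belong to $\mathfrak l$. The sum of the roots along the path is a root, and removing one endpoint splits it as required.

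There remains the case of maximal $\mathfrak p$ with $\mathfrak n=\mathfrak g_1\oplus\mathfrak g_2$ and $\mathfrak g_2\ne0$. Outside the two listed families, $\mathfrak g_1$ contains roots $\alpha,\beta$ of equal length, at angle $120^\circ$, whose difference is not a root. In simply laced type, take any two roots of $\mathfrak g_1$ whose sum is a root. The other cases are as follows, in Bourbaki's notation.

| Type | $\alpha$ | $\beta$ |
|---|---|---|
| $(B_n,\alpha_r)$ or $(C_n,\alpha_r)$, $2\le r<n$ | $\varepsilon_1-\varepsilon_n$ | $\varepsilon_2+\varepsilon_n$ |
| $(F_4,\alpha_1)$ | $\varepsilon_1-\varepsilon_3$ | $\varepsilon_2+\varepsilon_3$ |
| $(F_4,\alpha_4)$ | $\frac12(1,1,1,1)$ | $\frac12(1,-1,-1,-1)$ |
| $(G_2,\alpha_2)$ | $\alpha_2$ | $3\alpha_1+\alpha_2$ |

The element $x=e_\alpha+e_\beta$ is a principal nilpotent of a subalgebra $\mathfrak{sl}_3$, so $(\operatorname{ad}x)^4\ne0$. For any $x\in\mathfrak g_1$, the operator $(\operatorname{ad}x)^4$ is symmetric for the Killing form, and its only possible nonzero component maps $\mathfrak g_{-2}$ to $\mathfrak g_2$. Thus $x\mapsto(\operatorname{ad}x)^4$ defines a nonzero $\mathfrak l$-map $S^4\mathfrak g_1\to S^2\mathfrak g_2$, and uniqueness fails. ∎

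## 6. Proof of Theorem D

Brylinski [Br, §3] asks for an associative product
$$\sigma\star\tau=\sigma\tau+\tfrac\hbar2\{\sigma,\tau\}+\sum_{p\ge2}\hbar^pC_p(\sigma,\tau)$$
on the smooth functions on $T^*(G/P)$ that are polynomial on the fibres. Her axioms are:

- $C_p$ lowers the total degree in the fibres by $p$;
- $C_p(\sigma,\tau)=(-1)^pC_p(\tau,\sigma)$;
- $\star$ commutes with complex conjugation;
- each $C_p$ is local on the base;
- $\xi\star\sigma-\sigma\star\xi=\hbar\{\xi,\sigma\}$ for every fundamental vector field $\xi$.

On a curved geometry we impose the last axiom for all infinitesimal automorphisms $\xi$.

**Existence.** Take $E=F=|\Lambda|^{1/2}$. The natural quantizations form a nonempty affine space by Theorem A. It carries two commuting affine involutions,
$$Q_k(\sigma)\mapsto(-1)^kQ_k(\sigma)^{\mathrm t},\qquad Q_k(\sigma)\mapsto\overline{Q_k(\bar\sigma)},$$
where $\mathrm t$ denotes the formal transpose. Averaging gives a $Q$ fixed by both.

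For $\sigma,\tau$ of degrees $k,l$, define $C_p(\sigma,\tau)$, of degree $k+l-p$, by
$$Q(\sigma)Q(\tau)=\sum_pQ\big(C_p(\sigma,\tau)\big).$$
The resulting product is associative, graded, real, natural and local on $M$. Transposing this identity gives parity. Principal symbols and parity then give $C_0(\sigma,\tau)=\sigma\tau$ and $C_1(\sigma,\tau)=\frac12\{\sigma,\tau\}$.

For a vector field $\xi$, the operator $Q(\xi)$ differs from the Lie derivative $L_\xi$ by a function. Both are skew under transposition, so they are equal. If $\xi$ is an infinitesimal automorphism, naturality gives $[L_\xi,Q(\sigma)]=Q(\{\xi,\sigma\})$. This is the last axiom.

**Extension.** As in [Br], let $G$ be a connected real form of a complex semisimple group, so that $G/P\subset X$. Put $R^k=H^0(X,S^kT_X)$ and $R=\bigoplus R^k$. Let $D$ be the algebra of global algebraic differential operators on half-forms on $X$.

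Let $q:R\to D$ be a $G$-equivariant quantization compatible with transposition and conjugation. By [Br, Proposition 5.1], the map $Q$ constructed above sends $R$ onto $D$. So $Q^{-1}q$ is the identity plus $G$-maps $\phi_{jk}:R^k\to R^j$ with $j<k$.

We claim that each $\phi_{jk}$ is the restriction of an equivariant differential operator $\Phi_{jk}:\Gamma(\Sigma^k)\to\Gamma(\Sigma^j)$.

Evaluation at the identity gives a map $\mathcal N_0\to(R^k)^*$ compatible with $\mathfrak g$ and $P$. It is surjective because an algebraic section is determined by its Taylor series. Its kernel is a weak module. By acyclicity of $\Sigma^j$ and $(*)$, the map
$$(\Sigma^j\otimes\mathcal N_0)^P\to\big(\Sigma^j\otimes(R^k)^*\big)^P$$
is surjective.

The right side contains the element $\sigma\mapsto(\phi_{jk}\sigma)(1)$. A lift of it is an equivariant differential operator $\Phi_{jk}$ which, on $R^k$, agrees with $\phi_{jk}$ at the identity. By equivariance they agree everywhere. This proves the claim.

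Thus $Q\circ(1+\sum\Phi_{jk})$ is an equivariant quantization extending $q$. By Theorem C(2) it extends to all geometries. Averaging over the two involutions does not change its restriction $q$, and the averaged quantization induces the required star product. ∎

## 7. Primitive symmetry algebras, and limits of the results

The aim stated in [LO] is to fix a maximal group of symmetries for which quantization remains possible. Theorem A shows that every finite-dimensional primitive algebra of symmetries allows quantization.

**Corollary 7.1.** *Let $\mathfrak a$ be a finite-dimensional transitive real Lie algebra of germs of vector fields, whose isotropy subalgebra $\mathfrak h$ is maximal. For every $\lambda$ there is an $\mathfrak a$-equivariant quantization on $\lambda$-densities.*

*Proof.* If $\mathfrak h$ has an invariant complement, there is an invariant connection $\nabla$, and we take $Q_k(\sigma)s=\langle\sigma,\nabla^ks\rangle$.

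The subalgebra $\mathfrak h$ contains no nonzero ideal of $\mathfrak a$. If $\mathfrak a$ has a nonzero abelian ideal $\mathfrak i$, then $\mathfrak a=\mathfrak h+\mathfrak i$. The intersection $\mathfrak h\cap\mathfrak i$ is an ideal, hence zero, so $\mathfrak i$ is an invariant complement.

Otherwise $\mathfrak a$ is semisimple, and $\mathfrak h$ is either reductive in $\mathfrak a$ or parabolic [Bk, VIII, §10]. The first case gives an invariant complement. The second is covered by Theorem A. ∎

**Finite dimensionality alone is not enough.** On $\mathbb R^2$, take the algebra spanned by $\partial_x$ and $Y_j=x^j\partial_y$ for $0\le j\le3$. Let $\xi,\eta$ be the fibre coordinates. On symbols independent of $y$, the field $Y_j$ acts as $-jx^{j-1}\eta\,\partial_\xi$, so $4Y_1Y_3-3Y_2^2$ acts as zero.

On operators independent of $y$, the same element acts as $\partial_y^2(\operatorname{ad}x)^4$. It sends any such operator with principal symbol $\xi^4$ to $24\,\partial_y^2\ne0$. So there is no equivariant quantization.

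For the last two remarks, recall that invariant differential operators correspond to homomorphisms of generalized Verma modules. When the weights are integral, an equivariant differential splitting on $G/P$ therefore gives a splitting of the corresponding sheaves of vector spaces on $X$.

**The shift $\mu-\lambda=1$ is always exceptional.** Let $d=\dim X>0$ and $\lambda\ne0$. For this shift, first-order operators form an extension of $\Omega^{d-1}_X$ by $\Omega^d_X$. Its connecting map
$$H^{d-1}(X,\Omega^{d-1}_X)\to H^d(X,\Omega^d_X)$$
is, up to a nonzero constant, cup product with $\lambda K$. This is nonzero because $-K$ is ample. So no equivariant $Q_1$ exists.

**The ordinary order cannot be replaced by the Heisenberg order.** For the CR sphere $S^3$, the variety $X$ is the full flag variety of $SL_3$. The sheaf of differential operators on a line bundle has $H^1=0$, because every $S^jT_X$ does.

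The associated graded sheaf for the Heisenberg filtration has as a direct summand the line bundle with fibre weight $-2\alpha_1$. By Bott's theorem, this line bundle has $H^1\ne0$. So the Heisenberg filtration has no equivariant differential splitting, although the ordinary filtration has one by Theorem A.
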